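\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bC}{\mathbf C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dfc}{\operatorname{def}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\de}{\delta}
\newcommand{\e}{\varepsilon}
\newcommand{\Tin}{T^{\mathrm{in}}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\title[Codimension two nodes in generic metrics]{Area-minimizing surfaces in generic metrics: the disappearance of codimension two nodes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
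Liu constructed $d$-dimensional area-minimizing integral currents whose singular sets are fractals of any dimension up to $d-2$, and left open what becomes of the codimension two stratum under generic perturbations of the metric. We prove that in a generic smooth metric, the non-flat singular points of density less than three have Hausdorff dimension at most $d-3$. This holds for all area-minimizing integral currents simultaneously, in every dimension and codimension, and the bound is sharp. In an arbitrary smooth metric, a larger set can only come from infinite order contact with two cleanly intersecting minimal sheets. The main tool is a blow-up theorem that allows gaps in the singular set: two sheets are joined by necks $zw=q(y)$, and the renormalized function $q$ is harmonic.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the following question of White (Problem 5.16 in \cite{GMT}):

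``\textit{One can also ask whether singularities in a homologically area minimizing cycle in a Riemannian manifold disappear after generic perturbations of the metric.}''

By Almgren's theorem \cite{FA}, the singular set of a $d$-dimensional area-minimizing integral current has dimension at most $d-2$. Answering another problem from the same list, Liu \cite{L1,L2,L5} showed that in smooth metrics it can be a fractal of any dimension in $[0,d-2]$. His singularities are crossings of two smooth sheets. For the hypersurface case see \cite{S3,L6}.

In \cite{L2}, Liu proved that the strata of codimension at least three in his examples turn into transverse intersections under generic perturbations. The proof shows that nearby minimizers still consist of two sheets. This fails in codimension two, where $\{zw=0\}$ can open up into $\{zw=\e\}$, and that case was left open. Our main result shows that this stratum loses its dimension in generic metrics.

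For an area-minimizing integral current $T$, let $\cN(T)$ be the set of interior singular points of density less than $3$ at which no tangent cone is supported in a plane. It contains every point with a tangent cone equal to the sum of two distinct planes.

\begin{thm}\label{gen}
Let $M$ be a closed smooth manifold of dimension $d+c$, with $d\ge3$ and $c\ge2$. There is a residual set of smooth metrics on $M$ in which every $d$-dimensional area-minimizing integral current $T$, in any open subset of $M$, satisfies
\[
\dim_{\cH}\cN(T)\le d-3 .
\]
\end{thm}

\begin{rem}
The bound is sharp. For $c=3$, transverse double points fill a set of dimension $d-3$ for open sets of metrics \cite{L2,L3}.
\end{rem}

\begin{rem}
The residual set does not depend on a homology class or on a boundary. For $d=3$, the set $\cN(T)$ has dimension zero, so Cantor sets of positive dimension as in \cite{L1} occur for no minimizer at all.
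\end{rem}

Liu's examples are built from smooth functions that vanish to infinite order on the prescribed set. The next result shows that, above dimension $d-3$, infinite order vanishing cannot be avoided. We call the sum of two distinct complex lines, times $\R^{d-2}$, a \emph{nodal cone}. The excess $E_N(p,r)$ is defined in Section \ref{pairs}. It is the scale-invariant $L^2$ distance in $B_r(p)$ from $T$ to the best pair of smooth minimal sheets, plus the $C^N$ norm of the \emph{defect} of that pair. The defect vanishes exactly when the sheets meet along a $(d-2)$-manifold with nodal tangent cones.

\begin{thm}\label{str}
Let $T$ be a $d$-dimensional area-minimizing integral current in any smooth metric. At every $p\in\cN(T)$ outside a set of Hausdorff dimension at most $d-3$, the following hold.
\begin{itemize}
\item The tangent cone is unique and nodal, and is approached at a power rate.
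\item $E_N(p,r)=O(r^m)$ as $r\to0$, for all $N$ and $m$.
\end{itemize}
\end{thm}

Both results rest on the following description of minimizers near a nodal cone. It assumes nothing about their singular sets.

\begin{thm}\label{blow}
Let $\bC=P_1+P_2$ be a nodal cone and $V=P_1\cap P_2$. Suppose that $\de_j\to0^+$ and that, in a fixed ball about the origin,
\begin{itemize}
\item $g_j$ converges smoothly to the flat metric and $\|g_j'-g_j\|_{C^3}=o(\de_j)$,
\item $T_j$ is area-minimizing for $g_j'$ and converges to $\bC$,
\item $S_j$ is a pair of $g_j$-minimal sheets converging smoothly to $\bC$,
\item $\|\dist(\cdot,S_j)\|_{L^2(\|T_j\|)}+\|\dfc(S_j,g_j)\|_{C^{10}}=O(\de_j)$.
\end{itemize}
Then, along a subsequence and in a smaller ball,
\[
\de_j^{-2}\dist^2(\cdot,S_j)\,\|T_j\|\rightharpoonup|v|^2\,\|\bC\|+\mu .
\]
Here $v$ is the limit of the heights of $T_j$ over $S_j$, divided by $\de_j$, and is harmonic on each plane. The measure $\mu$ is supported in $V$, and there is a harmonic function $q:V\to\C$ with
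\[
C^{-1}|q|^2\,\cH^{d-2}\le\mu\le C|q|^2\,\cH^{d-2}\quad\text{on }V.
\]
The constant $C$ and the ratio of the two radii depend only on $d$, $c$ and a lower bound for the angle between the planes.
\end{thm}

\begin{rem}
We do not treat flat singular points or points of density at least $3$. We also do not prove that the remaining set is a submanifold, as conjectured in \cite{L2}. Whether the whole singular set has dimension at most $d-3$ in generic metrics remains open.
\end{rem}

Generic smoothness is known for two-dimensional minimizers \cite{W2} and for hypersurfaces in ambient dimension at most $11$ \cite{CMSW}. It fails in most other cases \cite{L3,L4}. In a fixed metric, the singular set is rectifiable and tangent cones are unique $\cH^{d-2}$-almost everywhere \cite{DS,DMS,KW}. These results say nothing about sets of dimension strictly between $d-3$ and $d-2$. The analysis near cylindrical cones goes back to Simon \cite{S2}, whose decay estimate requires the singular set to have no large gaps. Near a pair of planes, \cite{BK,BMW} obtain regularity under structural hypotheses that exclude necks. For uniqueness of tangent cones in the special Lagrangian setting, see \cite{CL,YL}.

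\subsection{Sketch of the proof}
A family of necks $zw=q(y)$ with $|q|\approx\de$ has area excess of order $\log(1/\de)\int|\nabla q|^2$. We prove Theorem \ref{blow} by showing that the part of $T_j$ near $V$, whose topology is unknown, can be exchanged for such a family at negligible cost. Since $v$ and $q$ are both harmonic, the excess satisfies a three circles inequality. Points of finite order then lie, after blow-up, in zero sets of polynomials, which gives Theorem \ref{str}. Finally, meeting at a complex angle is an overdetermined condition on two minimal sheets. A small, rapidly oscillating change of the metric violates it for all minimizers at once.

Several ideas are borrowed. The radial test fields come from \cite{S2}, and three circles arguments near cylindrical cones from \cite{Sz}. The comparison with curved minimal sheets follows \cite{BDF}. Our closed forms start from the projection forms used in \cite{L1}. The covering argument in Section \ref{power} is that of \cite{CN}. The separation of finite and infinite order points is modelled on \cite{FRS}, and the Baire argument on Lewy's proof of nonsolvability \cite{HL}.

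\section{Basic notions and preliminaries}

\subsection{Currents and nodal cones}
Put $k=d-2$ and $n=d+c$. We work in a coordinate chart. A current is area-minimizing in an open set if it has no boundary there and minimizes mass near each point. In a sequence of minimizers, each term minimizes in the whole ball considered. We write $T_{p,r}$ for the image of $T$ under $p'\mapsto(p'-p)/r$, and $g_{p,r}=g(p+r\,\cdot)$. We use monotonicity, compactness, slicing, Allard's theorem and Almgren's stratification without comment \cite{FA,S1}. Integrals over $T$ are taken with respect to $\|T\|$.

\begin{defn}
A sum $\bC=P_1+P_2$ of oriented $d$-planes is \emph{nodal} for an inner product $e$ if
\begin{itemize}
\item $V=P_1\cap P_2$ has dimension $k$,
\item the oriented $2$-planes $P_i\cap V^\perp$ are complex lines for an orthogonal complex structure on their span.
\end{itemize}
\end{defn}

By Morgan \cite{FM}, two-dimensional area-minimizing cones are sums of planes that are complex for one orthogonal complex structure on their span. So a minimizing cone of density less than $3$ with $k$ translation symmetries is nodal or supported in a plane. By stratification,
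\begin{equation}\label{strat}
\dim_\cH\{p\in\cN(T):\text{no tangent cone at $p$ is nodal}\}\le k-1 .
\end{equation}

To a nodal cone we attach linear coordinates $(y,z,w,h)\in\R^k\times\C\times\C\times\R^{c-2}$ with
\[
P_1=\{w=h=0\},\qquad P_2=\{z=h=0\}.
\]
The directions $y$, $(z,w)$ and $h$ are mutually orthogonal, and $z,w$ are unit speed complex coordinates on the two lines. We write $x=(z,w,h)$, also for the corresponding vector field.

\subsection{Pairs of sheets and the excess}\label{pairs}
Fix a reference inner product $e^0$, a nodal cone $\bC^0=P_1^0+P_2^0$ for it, its coordinates, and a small $\e_0>0$. A \emph{pair} $S$ consists of two graphs
\[
S_1=\{(w,h)=s_1(y,z)\},\qquad S_2=\{(z,h)=s_2(y,w)\}
\]
over $P_i^0\cap B_2$, with $\|s_i\|_{C^1}\le\e_0$.

For each $|y|\le1$ there is a unique $(z,w)$ such that both sheets have a point over $(y,z,w)$. Let $b(y)$ be the difference of the $h$-coordinates of these points. After $S_2$ is moved by $h\mapsto h+b(y)$, the sheets meet along a $k$-manifold. At its point over $y$, apply Gram--Schmidt in a metric $g$ to the $z$- and $w$-frames. This gives oriented orthonormal bases of its normal planes in the two sheets. Let $(m_{ij})$ be the matrix of inner products between these bases, and put
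\[
a(y)=(m_{11}-m_{22})+i(m_{12}+m_{21}).
\]
Then $a(y)=0$ exactly when the two tangent planes form a nodal cone.

\begin{defn}
The \emph{defect} of $S$ is $\dfc(S,g)=(b,a)$. For $N\ge10$, the \emph{excess} is
\[
E_N(T,g)=\inf_{S\ g\text{-minimal}}\Big\{\Big(\int_{T\cap B_1}\dist^2(\cdot,S)\Big)^{1/2}+\|\dfc(S,g)\|_{C^N(|y|\le1)}\Big\}.
\]
We write $E_N(p,r)=E_N(T_{p,r},g_{p,r})$, and usually drop $N$.
\end{defn}

Passing to scale $r$ replaces $(b,a)$ by $(r^{-1}b(r\,\cdot),a(r\,\cdot))$. At a nodal cone in a constant metric, let $\dfc'(v,\gamma)$ be the linearization of the defect with respect to changes $v$ of the sheets and $\gamma$ of the metric. It has constant coefficients. Its first component involves only $v|_V$, and its second only $\nabla v|_V$ and $\gamma|_V$.

Let $\cU$ be a small compact neighborhood of $(e^0,\bC^0)$ in the space of all $(e,\bC)$ with $\bC$ nodal for $e$. We require its cones to be pairs with $\|s_i\|_{C^1}\le\e_0/2$. One more smallness condition is imposed in Section \ref{pert}. Countably many such neighborhoods cover the space, and we fix such a cover. In Theorem \ref{str}, the excess is taken for any member that contains $g(p)$ and the tangent cone.

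We call $(T,g)$ \emph{$\e$-close} if, in $B_3$ and for some $(e,\bC)\in\cU$, the metric $g$ is within $\e$ of $e$ in a fixed distance for the $C^\infty$ topology, and $T$ is within $\e$ of $\bC$ in flat distance and in total mass.

We will use two standard facts.
\begin{itemize}
\item Let $(T_j,g_j)\to(\bC,e)$. Then $g_j$-minimal pairs whose $L^2$ distance from $T_j$ tends to $0$ converge smoothly to $\bC$ in the interior.
\item Let $S_j$ be such pairs. If the metric is changed by $t_j(\gamma+o(1))$, with $t_j\to0$, and $v$ solves the corresponding linearized equation on $\bC$, then in a smaller ball there are minimal pairs $S_j+t_j(v+o(1))$. This is the implicit function theorem for the Dirichlet problem.
\end{itemize}

\subsection{The flat calibration}
Until the end of Section \ref{secblow}, the limit metric is Euclidean and the coordinates are those of $\bC$. Let $\omega$ be the K\"ahler form of the $(z,w)$-space, and let $\phi_0=dy\wedge\omega$, where $dy=dy_1\wedge\dots\wedge dy_k$. This form calibrates exactly the set $\mathcal F$ of planes $V\times(\text{complex line})$. For a point $p=(y,x)$ and a unit simple $d$-vector $\xi$, put
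\[
\Lambda_0=1-\phi_0(\xi),\qquad K=\sum_{\alpha=1}^k|e_\alpha^\perp|^2,\qquad G=\Lambda_0+\dist^2(p,\bC)+|x^\perp|^2 .
\]
Here $e_\alpha=\partial_{y_\alpha}$, and $\perp$ denotes the component normal to $\xi$.

On a graph $v=(w,h)$ of slope $o(1)$ over $P_1$, expansion of the area element gives
\begin{equation}\label{quad}
\Lambda_0=\tfrac12(1+o(1))\big(c_0|\nabla_yw|^2+4c_0|\partial_{\bar z}w|^2+|\nabla h|^2\big),
\end{equation}
where $c_0$ is the squared sine of the angle between the two lines. By unitary invariance, $\Lambda_0\asymp\dist^2(\xi,\mathcal F)$, and hence $K\lesssim\Lambda_0$. On such a graph we also have
\begin{equation}\label{Gq}
G\asymp|\nabla_yw|^2+|\partial_{\bar z}w|^2+|\nabla h|^2+|v|^2+|z|^2|\nabla v|^2 .
\end{equation}
The zero set of $G$ is $\Sigma=\Sigma_0\cup\Sigma_1\cup\Sigma_2$, where $\Sigma_0=V\times\mathcal F$ and $\Sigma_i=\{p\in P_i,\ \xi=P_i\}$.

\begin{lem}\label{van}
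On bounded sets, a function $R(p,\xi)$ that vanishes on $\Sigma$ satisfies $|R|\lesssim\|R\|_{C^2}\sqrt G$. If $dR$ also vanishes on $\Sigma$, then $|R|\lesssim\|R\|_{C^4}G$.
\end{lem}

\begin{proof}
If $\xi$ is away from $P_1$ and $P_2$, then $\sqrt G$ is comparable to the distance to $\Sigma_0$, and the claim is clear. Near $P_1$, describe $\xi$ by its slope $t=\partial_zw$ and the remaining slopes $t'$. Then $\sqrt G\asymp|(t',w,h)|+|z||t|$. Expand $R$ in $(t',w,h)$. The constant term vanishes on $\{z=0\}$ and on $\{t=0\}$, so it is $O(|z||t|)$. If $dR$ vanishes on $\Sigma$, the constant term is $O(|z|^2|t|^2)$ and the linear coefficients are $O(|z||t|)$.
\end{proof}

\subsection{Adapted metrics and closed forms}
\begin{defn}
A metric $\tilde g$ is \emph{adapted} if
\begin{itemize}
\item $P_1$ and $P_2$ are minimal,
\item along $V$, the directions $y$, $(z,w)$, $h$ are mutually orthogonal, and $\tilde g$ is Hermitian in $(z,w)$.
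\end{itemize}
\end{defn}

\begin{lem}\label{form}
Let adapted metrics $\tilde g$ converge smoothly to the flat metric, and let $\|g'-\tilde g\|_{C^3}\lesssim\de\to0$. Then there are closed $d$-forms $\phi$ with
\[
\Lambda:=|\xi|_{g'}-\phi(\xi)=\Lambda_0+R_1+R_2+R_3,
\]
where
\begin{itemize}
\item $R_1\to0$ smoothly, and $R_1$ and $dR_1$ vanish on $\Sigma$,
\item $\|R_2\|_{C^3}\lesssim\de$, and $R_2$ vanishes on $\Sigma$,
\item $\|R_3\|_{C^1}\lesssim\de^2$.
\end{itemize}
In particular,
\begin{equation}\label{err}
|\Lambda-\Lambda_0|\le\mathfrak e:=o(1)G+C\de\sqrt G+C\de^2 .
\end{equation}
\end{lem}

\begin{proof}
First let $g'=\tilde g$. Let $\phi_i$ be the pullback of the volume form of $P_i$ by the nearest point projection. Since $P_i$ is minimal, $|\xi|_{\tilde g}-\phi_i(\xi)$ and its differential vanish on $\Sigma_i$.

Let $A_1$ take a form to its Taylor polynomial of weight at most one, where $w,h,dw,dh$ have weight one. Define $A_2$ in the same way with $z$ in place of $w$. These are commuting projections, and they commute with $d$. A form in $\ker A_i$, viewed as a function of $(p,\xi)$, vanishes on $\Sigma_i$ together with its differential.

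Every monomial of a $d$-form contains at least two $x$-differentials. Thus $A_1A_2$ keeps only the terms along $V$ consisting of $dy$, one real $z$-differential and one real $w$-differential. Since $\tilde g$ is Hermitian, these terms of both $\phi_1$ and $\phi_2$ equal those of $\operatorname{vol}_V\wedge\omega_{\tilde g}$. Hence the closed form
\[
\phi=A_1\phi_1+A_2\phi_2-A_1A_2\phi_1
\]
satisfies $A_i\phi=A_i\phi_i$, and equals $\operatorname{vol}_V\wedge\omega_{\tilde g}$ along $V$. So $\Lambda$ and $d\Lambda$ vanish on $\Sigma_1\cup\Sigma_2$. By Wirtinger's inequality, $\Lambda$ and its $y$- and $\xi$-derivatives vanish on $\Sigma_0$.

It remains to correct the $x$-derivative on $\Sigma_0$. Extend $\Lambda$ to be homogeneous of degree one in $\xi$, and take $\xi=e_1\wedge\dots\wedge e_k\wedge u\wedge iu$ with $u=(u_z,u_w)$. The derivative is linear in $x$ and Hermitian in $u$. The conditions on $\Sigma_1$ and $\Sigma_2$ show that its diagonal entries vanish. They also show that its off-diagonal entry vanishes when $x$ lies on either line. So the derivative is $\re(\ell(y,h)u_z\bar u_w)$, with $\ell$ linear in $h$. We cancel it by adding a form
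\[
dy\wedge d\re\big(\ell'(y,h)\,z\,d\bar w\big),
\]
with $\ell'$ a constant multiple of $\ell$. This form is closed, vanishes along $V$, and lies in $\ker A_1\cap\ker A_2$. For the flat metric the construction gives $\phi_0$, so $R_1\to0$.

For general $g'$, let $f$ be the part of $|\xi|_{g'}-|\xi|_{\tilde g}$ that is linear in $g'-\tilde g$. On $\Sigma_0$ it is Hermitian in $u$, so it agrees there with $dy\wedge\omega'(y)$ for a $(1,1)$-form $\omega'(y)$. It then agrees on all of $\Sigma$ with a closed form
\[
dy\wedge\big(\omega'(y)+if_1(y,z)\,dz\wedge d\bar z+if_2(y,w)\,dw\wedge d\bar w\big),\qquad f_i(y,0)=0.
\]
Add this form to $\phi$. Finally, \eqref{err} follows from Lemma \ref{van}.
\end{proof}

\section{Proof of Theorem \ref{blow}}\label{secblow}

We drop the index $j$ and pass to subsequences freely. After a fixed rescaling, everything is defined in a large ball. The range of $y$ shrinks finitely many times and always contains $\{|y|\le1\}$.

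\subsection{Setting up the coordinates}
Move the second sheet by $b(y)=O(\de)$. The sheets now intersect cleanly. Choose coordinates, converging smoothly to the given ones, in which they are $P_1$ and $P_2$. By further changes that are linear in $x$, arrange that along $V$ the directions $y$, $(z,w)$, $h$ are $g$-orthogonal and $z,w$ are conformal.

The non-Hermitian part of $g$ along $V$ has size $|a|=O(\de)$. Subtract it. The planes now have mean curvature $O(\de)$. Remove that of $P_1$ by adding a tensor $\ell(y,z;w,h)|dz|^2$, with $\ell$ linear in $(w,h)$. This changes neither the metric along $V$ nor the first variation of $P_2$. Treat $P_2$ in the same way. We obtain adapted metrics $\tilde g$, converging smoothly to the flat metric, such that
\begin{equation}\label{H}
\|g'-\tilde g\|_{C^3}\lesssim\de,\qquad\int_T\dist^2(\cdot,\bC)\lesssim\de^2,\qquad T\to\bC .
\end{equation}

Moving the sheets by $O(\de)$ does not change the part $\mu$ of the limit measure that is carried by $V$. Since $\phi$ is closed, $T$ minimizes $\int\Lambda$. The next two subsections use only \eqref{H}.

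\subsection{The energy estimate}
Away from $V$, Allard's theorem writes $T$ as two graphs with $C^2$ norm $O(\de)$. Divided by $\de$, they converge in $C^1_{\rm loc}$ to a function $\hat v$ with bounded Laplacian.

\begin{lem}\label{cacc}
We have $\int_TG\lesssim\de^2$, and $\hat v$ extends across $V$ as a $C^1$ function on each plane.
\end{lem}

\begin{proof}
Let $t$ be the $\tilde g$-distance to $P_1$, and let $\theta$ be the unoriented tilt of $\xi$ from $P_1$. Since $P_1$ is $\tilde g$-minimal, the field $X=\nabla(t^2/2)$ has tangential $g'$-divergence at least $C^{-1}\theta^2-Ct^2-C\de^2$. Testing stationarity with $\zeta^2X$ gives
\[
\int_T\zeta^2\theta^2\lesssim\int_T(\zeta^2+|\nabla\zeta|^2)\,t^2+\de^2 .
\]
Take $\zeta$ to be a cutoff times $(\dist(\cdot,P_2)-\dist(\cdot,P_1))_+$, and argue likewise for $P_2$. Where $P_1$ is the nearer plane, we have $|x^\perp|\lesssim t+|x|\theta$ and $|x|\lesssim t+\zeta$. Hence $\int_T|x^\perp|^2\lesssim\de^2$.

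Next let $\psi=\psi(y)$. The first variation of $\Lambda_0$ along $\psi x$ is exactly
\begin{equation}\label{dil}
\psi\,(2\Lambda_0+K)-\sum_\alpha\partial_\alpha\psi\;x^\perp\cdot e_\alpha^\perp .
\end{equation}
Indeed, $\dv_\xi x=2+K$, the Lie derivative of $\phi_0$ along $\psi x$ is $2\psi\phi_0$, and $x^\top\cdot e_\alpha=-x^\perp\cdot e_\alpha^\perp$. The flow of $x$ preserves $\Sigma$. So by Lemma \ref{van}, the first variation of $\Lambda-\Lambda_0$ along $\psi x$ is bounded by
\begin{equation}\label{dilerr}
|\psi|\,\mathfrak e+|\nabla\psi|\,|x^\perp|\big(o(1)\sqrt G+C\de\big).
\end{equation}
Take $\psi=\zeta^2$ and cut off in $|x|$ in the graphical region, where $G\lesssim\de^2$. After absorbing terms we get $\int_T\zeta^2\Lambda_0\lesssim\de^2$.

By \eqref{Gq}, the functions $\hat v$, $\nabla_y\hat v$, $\partial_{\bar z}\hat w$ and $\nabla\hat h$ are in $L^2(P_1\setminus V)$. Since $V$ has zero capacity, these are also the distributional derivatives across $V$. So $\hat v\in H^1_{\rm loc}$, and its equation holds across $V$. The same applies on $P_2$.
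\end{proof}

In the setting of the theorem, $\hat v$ differs from $v$ only by the limit of $b/\de$. Off $V$ the function $v$ is harmonic, because $g'-g=o(\de)$. By the last paragraph it is harmonic on each whole plane.

\subsection{The size of the necks}
\begin{lem}\label{bdd}
We have $\mu\le C\cH^k$.
\end{lem}

\begin{proof}
Let $\mathfrak m$, $\mathfrak j_\alpha$ and $\mathfrak k$ be the restrictions to $V$ of the limits of $\de^{-2}\|T\|$ multiplied by $|x^\perp|^2$, $x^\perp\cdot e_\alpha^\perp$ and $2\Lambda_0+K$, respectively. In each identity below we insert a cutoff $\chi(|x|/r)$, divide by $\de^2$, let $j\to\infty$, and then let $r\to0$. The terms containing $\chi'$ are $O((G+\de^2)/r)$ and live where $|x|\asymp r$. They disappear because $\hat v\in C^1$. The errors \eqref{dilerr} disappear by Cauchy--Schwarz.

From \eqref{dil} we get
\begin{equation}\label{m1}
\int\psi\,d\mathfrak k=\sum_\alpha\int\partial_\alpha\psi\,d\mathfrak j_\alpha .
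\end{equation}
Next consider $\Omega=|x|^2\omega-x^\flat\wedge\iota_x\omega$. It satisfies
\[
d\Omega=4x^\flat\wedge\omega,\qquad x^\flat\wedge\Omega=|x|^2x^\flat\wedge\omega .
\]
Varying $\Lambda_0$ by the linear map $u\otimes x^\flat$ gives, for any vector $u$,
\[
(x^\flat\wedge\iota_u\phi_0)(\xi)=u^\top\cdot x+O\big(|x||u|\Lambda_0+|x||u^\perp|\sqrt{\Lambda_0}\big).
\]
Taking $u=x$ and $u=e_\alpha$, we obtain
\begin{align*}
(\Omega\wedge dy)(\xi)&=|x^\perp|^2+O(|x|G),\\
(x^\flat\wedge\iota_{e_\alpha}\phi_0)(\xi)&=-x^\perp\cdot e_\alpha^\perp+O(|x|G).
\end{align*}
Applying $\partial T=0$ to $\psi\,\Omega\wedge\iota_{e_\alpha}dy$ therefore yields $\int\partial_\alpha\psi\,d\mathfrak m=4\int\psi\,d\mathfrak j_\alpha$. Together with \eqref{m1} this gives
\[
\Delta\mathfrak m=4\mathfrak k\ge0 .
\]
So $\mathfrak m$ is a nonnegative subharmonic function of bounded mass, and is locally bounded.

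Finally let $f=|h|^2+|zw|^2/|x|^2\asymp\dist^2(\cdot,\bC)$. This function is $C^1$ and homogeneous of degree two, and $|\nabla f|\lesssim\sqrt f$. Hence $\dv_\xi(fx)\ge3f-C\sqrt f\,|x^\perp|$. Testing stationarity with $\psi fx$ gives $\mu\lesssim\mathfrak m$.
\end{proof}

From now on $\beta>0$ is a small fixed number.

\begin{lem}\label{graph}
Outside a tube of radius comparable to $\de^{1/2-\beta}$ about $V$, the current $T$ consists of two graphs, over $\{|z|\ge\de^{1/2-\beta}\}\subset P_1$ and $\{|w|\ge\de^{1/2-\beta}\}\subset P_2$. Their slopes are $o(1)$ and their heights are $o(|x|)$, uniformly.
\end{lem}

\begin{proof}
By Lemmas \ref{cacc} and \ref{bdd}, the limit of $\de^{-2}\dist^2(\cdot,\bC)\|T\|$ gives mass at most $C\lambda^k$ to balls of radius $\lambda$ centered on $V$. Fix $\lambda$ small in terms of $\beta$. By compactness we get the following statement. If $\de$ is small, $(T,\tilde g)$ is close enough to the flat cone, and \eqref{H} holds with given constants, then \eqref{H} holds with the same constants for $T_{p,\lambda}$, $p\in V$, with $\lambda^{-2-\beta/2}\de$ in place of $\de$.

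Iterate this statement at a fixed $p\in V$. At scale $r\ge\de^{1/2-\beta}$ the parameter is at most $C\de r^{-2-\beta/2}\lesssim\de^\beta$. Closeness to $\bC$ is not lost in the iteration. Otherwise, at the first scale where it fails, we would obtain a limit supported in $\bC$ and close to $\bC$. By the constancy theorem that limit equals $\bC$, a contradiction.

So $T_{p,r}\to\bC$ uniformly in $p\in V$ and $r\ge\de^{1/2-\beta}$, and Allard's theorem applies.
\end{proof}

\subsection{Comparison with a family of conics}
Put $L=\log(1/\de)$. Constants may now depend on $\beta$ unless we say otherwise. We write $A\lessapprox B$ for $A\lesssim\de^{-C\beta}B$, where $C$ is an absolute constant.

For the rest of this section, $v=(w,h)$ denotes the graph function of $T$ over $P_1$. Every statement about it has a twin over $P_2$. With $z=re^{i\theta}$, write
\[
w=\sum_mw_m(y,r)e^{im\theta},\qquad q_1(y,r)=r\,w_{-1}(y,r),
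\]
and define $q_2$ from the other graph. Since $\int|\nabla_yw|^2\lesssim\de^2$, we can choose
\[
\rho\in[\de^{1/2-\beta},\de^{1/2-2\beta}]\quad\text{with}\quad L\,\|\nabla_yq_1(\cdot,\rho)\|_{L^2}^2\lesssim\de^2 .
\]
Let $\tilde q$ be the mollification of $q_1(\cdot,\rho)$ at scale $\rho$. By Lemma \ref{graph}, $|\tilde q|=o(\rho^2)$ and $|\nabla\tilde q|=o(\rho)$.

Let $\Tin$ be $T$ minus the graphs over $\{|z|\ge\rho\}$ and $\{|w|\ge\rho\}$. On it $|x|\lesssim\rho$. Put
\[
F=zw,\qquad u=(F-\tilde q,\ \rho h).
\]
By monotonicity,
\begin{equation}\label{mass}
\|T\|\big(\{|y-y_0|\le\rho,\ |x|\le r\}\big)\lesssim\rho^kr^2\qquad\text{for }r\lesssim\rho .
\end{equation}

\begin{lem}\label{conic}
For $\rho\le r\le1$ and $i=1,2$,
\begin{gather}
\|q_i(\cdot,r)-\tilde q\|_{L^2}\lesssim\de r,\qquad L\|\tilde q\|_{H^1}^2\lesssim\de^2,\label{c1}\\
\int\big|v(y,re^{i\theta})-(\tilde q/z,0)\big|^2\,dy\,d\theta\lesssim\de^2\log(2/r),\label{c2}\\
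\int_{\Tin}|\nabla^Tu|^2\lessapprox\de^3,\qquad\int_{\Tin}\frac{|u|^2}{|x|}\lessapprox\de^{7/2}.\label{c3}
\end{gather}
\end{lem}

\begin{proof}
The functions $f_m=\partial_rw_m-mw_m/r$ are the Fourier coefficients of $2\partial_{\bar z}w$. So $\sum_m\int|f_m|^2\,r\,dr\,dy\lesssim\de^2$. For $m\ge0$, integrate this equation inwards from $r=1$ and use Cauchy--Schwarz. This gives
\begin{equation}\label{pos}
\sum_{m\ge0}(m+1)\|w_m(\cdot,r)\|_{L^2}^2\lesssim\de^2\log(2/r).
\end{equation}
Radial integration gives the same bound for $\int|h|^2\,dy\,d\theta$. For $m<0$, integrate outwards from $\rho$ to get
\begin{equation}\label{neg}
\sum_{m<0}\big\|w_m(\cdot,r)-(\rho/r)^{|m|}w_m(\cdot,\rho)\big\|_{L^2}^2\lesssim\de^2 .
\end{equation}

Now apply Stokes' theorem on the slices $\Tin_y$. Their boundary consists of the two circles $|z|=\rho$ and $|w|=\rho$. If $F_m$ are the Fourier coefficients of $F$ on these circles, then
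\[
\int_{\Tin_y}\tfrac i2\,dF\wedge d\bar F=\pi\sum_{\text{circles}}\sum_mm|F_m|^2 .
\]
Since $F$ is holomorphic,
\[
\big(\tfrac i2\,dy\wedge dF\wedge d\bar F\big)(\xi)\ge C^{-1}|\nabla^\xi F|^2-C|x|^2\Lambda_0 .
\]
Integrate in $y$ and use \eqref{pos}. We obtain
\begin{equation}\label{jac}
\int_{\Tin}|\nabla^TF|^2+\rho^2\sum_{m\le-2}\|w_m(\cdot,\rho)\|_{L^2}^2\lesssim\rho^2\de^2L .
\end{equation}

Similarly, $\int_{\Tin_y}dw\wedge dz=2\pi i\,(q_1-q_2)(y,\rho)$. Let $A(y)=\int_{\Tin_y}(1-\omega)$, so that $\int A\,dy\lesssim\de^2$. The slice has mass at most $C\rho^2+A$, and $|dz\wedge dw|\lesssim\sqrt{1-\omega}$ on it. Hence $|q_1-q_2|^2\lesssim A(\rho^2+A)$. We also have $|q_i|\le\rho^2$. Distinguishing the cases $A\le\rho^2$ and $A>\rho^2$, we get
\[
|q_1-q_2|^2(y,\rho)\lesssim\rho^2A(y).
\]
With \eqref{pos}--\eqref{jac}, this proves the first part of \eqref{c1} and \eqref{c2}. The $L^2$ bound on $\tilde q$ follows from \eqref{c2} and $\int|v|^2\lesssim\de^2$. The bound on $\nabla\tilde q$ follows from the choice of $\rho$.

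The first part of \eqref{c3} follows from \eqref{jac}, from $|\nabla^Th|^2\lesssim\Lambda_0$, and from \eqref{mass}. For the second, test the first variation of $\Tin$ with $\zeta(y)^2|u|^2x/|x|$, and use $\dv_\xi(x/|x|)\ge1/(2|x|)$. After absorbing terms,
\[
\int_{\Tin}\zeta^2\frac{|u|^2}{|x|}\lesssim\rho\int_{\Tin}\big(|\nabla^Tu|^2+|u|^2\big)+\int_{\partial\Tin}\zeta^2|u|^2 .
\]
Here $|u|\lesssim\rho^2$ and $\Tin$ has mass $O(\rho^2)$. The boundary term is $O(\rho^3\de^2L)$ by \eqref{c2}.
\end{proof}

By \eqref{c1}, the functions $\sqrt L\,\tilde q/\de$ converge in $L^2$ to some $q\in H^1$, and $q$ does not depend on $\beta$.

Put $\tau=\de^{7/10}$. On $\Tin\cap\{|x|\ge\tau\}$ define
\[
\sigma=\frac{|u|}{|x|},\qquad\eta=\frac{|\nabla^Tu|+\sigma}{|x|},\qquad\nu=\frac{|\nabla\tilde q|}{|x|},
\]
and extend these functions by zero. From \eqref{mass}, \eqref{c1} and \eqref{c3},
\begin{equation}\label{inner}
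\int_{\Tin}\frac{\sigma^2}{|x|}\lessapprox\de^{2.1},\qquad\int_{\Tin}\Big(\eta^2+\frac{\sigma^2}{\tau^2}\Big)\lessapprox\de^{1.4},\qquad\int_{\Tin}\nu^2\lesssim\de^2 .
\end{equation}

We can now compare $\mu$ with $q$. By \eqref{c2}, the two graphs contribute to $\mu$ a measure comparable to $|q|^2\cH^k$. The region $|x|\le\tau$ contributes nothing, since $\tau^4=o(\de^2)$. On the rest of $\Tin$ we have $\dist(\cdot,\bC)\lesssim\sigma+|\tilde q|/|x|$. By \eqref{inner} and \eqref{mass}, this part contributes at most $C|q|^2\cH^k$. So $\mu\asymp|q|^2\cH^k$, and it remains to prove that $q$ is harmonic.

\subsection{The competitor}
Let $q'\in H^1$ agree with $q$ on $\{|y|\ge1/2\}$. We will show that $\int|\nabla q|^2\le\int|\nabla q'|^2$. We call $\int\Lambda$ the \emph{cost} of a surface. By \eqref{err}, $|\Lambda|\lesssim G+\de^2$.

Fix a large integer $J$, and divide $\{1/2<|y|<1\}$ into $J$ shells of width $2s$. Fix a smooth $q_*$ that has $0$ as a regular value and satisfies $\|q_*-q'\|_{H^1}\le s/J$. Fix a small $r_0>0$. We change $T$ only in $\Tin$ and in the graphs over $\{|z|\le r_0\}$ and $\{|w|\le r_0\}$, and costs refer to this region. We write $o_*(1)$ for quantities that tend to $0$ when first $j\to\infty$, then $r_0\to0$, and then $J\to\infty$.

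\subsubsection{The model surface}
Let $\chi(|z|)$ increase from $0$ to $1$ on $[\rho,\rho\de^{-\beta}]$, linearly in $\log|z|$. Let $\chi_0$ do the same on $[r_0^2,r_0]$. Put $Q_*=\de L^{-1/2}q_*$ and
\begin{align*}
v^\sharp&=(1-\chi)\,(\tilde q/z,0)+\chi v,\\
v_*&=(1-\chi_0)\,(Q_*/z,0)+\chi_0v .
\end{align*}
By \eqref{Gq}, \eqref{c1} and \eqref{c2}, the graph of $v^\sharp$ has $\int G\lesssim\de^2$. Choose a shell $\{R-s\le|y|\le R+s\}$ on which each of the following has integral $O(\de^2/J)$:
\begin{itemize}
\item $G$, on $T$ and on the graphs of $v^\sharp$,
\item $L(|\tilde q|^2+|\nabla\tilde q|^2)$ and $\de^2(|q|^2+|\nabla q|^2)$.
\end{itemize}
Let $\psi(y)$ be a cutoff equal to $1$ for $|y|\le R-s$ and to $0$ for $|y|\ge R$. Put $Q=\tilde q+\psi(Q_*-\tilde q)$. The \emph{model surface} consists of the conics
\[
\{zw=Q(y),\ h=0,\ |z|\le\rho,\ |w|\le\rho\},
\]
the graph of $v^\sharp+\psi(v_*-v^\sharp)$ over $\{\rho\le|z|\le r_0\}$, and the twin of this graph. These pieces fit together. The graphs have slope $o(1)$ and agree with $T$ at radius $r_0$.

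Write half of a conic as the graph $w=Q/z$ over $\{|Q|^{1/2}\le|z|\le\rho\}$. This shows that the conics have
\begin{equation}\label{ccost}
\int G\le C\int\big(|\nabla Q|^2+|Q|^2\big)\log(\rho^2/|Q|)\,dy,
\end{equation}
with $C$ independent of $\beta$. We may add one constant of modulus at most $\de^2$ to both $\tilde q$ and $Q_*$ without affecting any estimate above. Averaging over this constant, we arrange that $0$ is a regular value of $Q$, and that on the shell the logarithm in \eqref{ccost} may be replaced by $CL$.

By \eqref{c2}, the integral of $|v_*-v^\sharp|^2$ over the shell is at most
\[
C\de^2\big(s^2J^{-2}+r_0+o(1)\big).
\]
The part of the graph of $v_*$ over $\{r_0^2\le|z|\le r_0\}$ has $\int G=o_*(1)\de^2$, because $\hat v\in C^1$. So by \eqref{Gq} and \eqref{ccost}, the model costs $o_*(1)\de^2$ over the shell.

For $|y|\le R-s$ we have $Q=Q_*$. The logarithm in \eqref{ccost} is then at most $5\beta L$ plus a function that is bounded in $L^1$. The graphs equal $Q_*/z$ on $\{\rho\le|z|\le r_0^2\}$, and $\log(1/\rho)\le L/2$. By \eqref{quad} and \eqref{err}, the model over $\{|y|\le R-s\}$ costs at most
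\begin{equation}\label{upper}
\de^2\Big(\pi c_0\int_{|y|\le R-s}|\nabla q'|^2+C\beta\|q'\|_{H^1}^2+o_*(1)\Big),
\end{equation}
with $C$ independent of $\beta$.

\subsubsection{Pushing $T$ towards the model}
Let $c_1>0$ be small, and consider the region where
\[
\Theta:=\frac{|F-\tilde q|}{|x|^2}+\frac{|h|}{|x|}\le2c_1 .
\]
There we define a retraction $\Pi$ onto $\{zw=\tilde q,\ h=0\}$ that preserves $y$. Put $\Pi(x)=(z,\tilde q/z,0)$ if $|w|\le|z|/2$, and $\Pi(x)=(\tilde q/w,w,0)$ if $|z|\le|w|/2$. In between, $\tilde q/F$ is close to $1$, and we put
\[
\Pi(x)=\big(z(\tilde q/F)^{\vartheta},\ w(\tilde q/F)^{1-\vartheta},\ 0\big),
\]
where $\vartheta$ is a smooth function of $|w|/|z|$ that goes from $0$ to $1$.

Let $\chi_1$ be the product of a cutoff in $\Theta$ and a cutoff in $|x|/\tau$. We take it equal to $1$ if $\Theta\le c_1$ and $|x|\ge2\tau$, and equal to $0$ if $\Theta\ge2c_1$ or $|x|\le\tau$. Define the displacement
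\[
D=\chi_1\,(\Pi-\mathrm{id})\ \text{ on }\Tin,\qquad D=v^\sharp-v\ \text{ on the graphs}.
\]
The two definitions agree on $\partial\Tin$. On $\Tin$ we have
\[
|D|\lesssim\min(\sigma,|x|),\qquad|\nabla^TD|\lesssim\eta .
\]
Moreover, the differential of $D$ is a bounded map plus a map of rank at most two and size $O(\nu)$. The latter comes from $\nabla\tilde q$.

On a layer $\{R'\le|y|\le R'+\tau\}$ contained in $\{R\le|y|\le R+s\}$, push $T$ forward by
\[
\mathrm{id}+\tau^{-1}(R'+\tau-|y|)\,D .
\]
Differentiating the scalar factor adds a map of rank one. So on $\Tin$ the Jacobian is at most $C(1+\nu^2)(1+|D|/\tau)$. At the image point, $G$ is at most $C\min(1,\,G+\eta^2+|D|^2/\tau^2)$. The image therefore costs at most the integral over the layer of
\[
C\big(G+\de^2+\eta^2+\sigma^2/\tau^2+\nu^2\rho/\tau\big).
\]
By \eqref{inner}, the integral of this function over the whole shell is $\lessapprox\de^{1.4}$. The graphs obey the same bound, since $\int|v^\sharp-v|^2\lessapprox\de^3$ by \eqref{c2}. For most $R'$, the layer thus costs
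\[
\lessapprox\tau\de^{1.4}=\de^{2.1},
\]
which is $o(\de^2)$ for small $\beta$.

\subsubsection{Filling the remainder}
At $|y|=R'$ the pushed graphs agree with the model. Inside the tube there remains the $(k+1)$-cycle
\[
Z=(\mathrm{id}+D)_\#\langle\Tin,|y|,R'\rangle-Y,
\]
where $Y$ is the family of conics over the sphere $\{|y|=R'\}$.

Call a point of $\Tin$ \emph{good} if $\chi_1=1$ and $\nu\le1$ there. At any other point we have $|x|\le2\tau$, or $\sigma\gtrsim|x|$, or $\nu>1$. By \eqref{inner},
\[
\int_{\Tin\setminus\text{good}}|x|(1+\nu^2)\lesssim\tau^3+\int_{\Tin}\Big(\frac{\sigma^2}{|x|}+\rho\nu^2\Big)\lessapprox\de^{2.1}.
\]
The good part of the slice is mapped into $Y$. So $Z=Z_1+(\theta-1)Y$, where $\theta$ is an integer valued function that vanishes where $|\nabla\tilde q|>C|x|$. For most $R'$ we have $\int|x|\,d\|Z_1\|\lessapprox\de^{2.1}$.

The projection $\pi_1=(y,z)$ sends $Z$ to a compactly supported cycle of top dimension in $\{|y|=R'\}\times\C$. Such a cycle is zero. Also, $\pi_1$ is injective on $Y$ off a null set. On the part of $Y$ where $|z|\ge|w|$ and $|\nabla\tilde q|\le C|x|$, its Jacobian is bounded below. Hence the integral of $|x||\theta-1|$ over this part is at most $C\int|x|\,d\|Z_1\|$. The part where $|w|\ge|z|$ is handled by the projection $(y,w)$. Where $|\nabla\tilde q|>C|x|$ we have $\theta=0$, and the integral is at most $C\rho\int_{|y|=R'}|\nabla\tilde q|^2$. So for most $R'$,
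\[
\int|x|\,d\|Z\|\lessapprox\de^{2.1}.
\]

The homotopy $(y,tx)$, $0\le t\le1$, contracts $Z$ into $V$, which carries no $(k+1)$-dimensional integral current. It therefore gives a filling of $Z$ of mass at most $C\int|x|\,d\|Z\|=o(\de^2)$.

\subsection{Conclusion}
Choose $R'$ so that all the estimates above hold. The model over $\{|y|\le R'\}$, the filling, the pushed layer and the rest of $T$ form a competitor for $T$. Its cost in the modified region is bounded by \eqref{upper}.

For a lower bound on the cost of $T$, use \eqref{err} and $\Lambda_0\ge0$. Keep only the graphs over $\rho\le r\le\de^\beta$. By \eqref{quad}, the cost is at least
\[
\pi c_0\sum_{i=1}^2\int_\rho^{\de^\beta}\int_{|y|\le R-s}|\nabla_yq_i(y,r)|^2\,dy\,\frac{dr}r-o_*(1)\de^2 .
\]
The interval has logarithmic length at least $(\frac12-3\beta)L$. By \eqref{c1}, the average of $\sqrt L\,q_i/\de$ over this interval tends to $q$ in $L^2$. Jensen's inequality and lower semicontinuity give the lower bound
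\[
\de^2\Big(\pi c_0(1-6\beta)\int_{|y|\le R-s}|\nabla q|^2-o_*(1)\Big).
\]
Compare this with \eqref{upper}, take the limits that define $o_*$, and then let $\beta\to0$. We find that $q$ minimizes the Dirichlet integral in $\{|y|<1/2\}$. This proves Theorem \ref{blow}.\qed

\section{Proof of Theorem \ref{str}}

We return to the notation of Section \ref{pairs}. For $A\in\mathbb N$, let $Z_A(T)$ be the set of points $p$ with the following properties.
\begin{itemize}
\item $T$ minimizes mass in $B_{4/A}(p)$.
\item There is a cone $\bC_p$ with $(g(p),\bC_p)\in\cU$ such that, for $r\le1/A$, the flat distance, the difference of masses and the $L^2$ distance from $T_{p,r}$ to $\bC_p$ in $B_3$ are at most $Ar^{1/A}$.
\end{itemize}
At such points $(T_{p,r},g_{p,r})$ is $\e$-close for all small $r$, locally uniformly in $p$. There are minimal pairs within $O(r)$ of $\bC_p$, so
\begin{equation}\label{first}
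E(p,r)=O(r^{1/A}).
\end{equation}

\subsection{Power decay}\label{power}
\begin{lem}\label{fast}
Outside a set of dimension at most $k-1$, every point of $\cN(T)$ lies in $Z_A(T)$ for some $\cU$ and $A$.
\end{lem}

\begin{proof}
By \eqref{strat} we need only consider points that have a nodal tangent cone. They have density $2$. Let $t_p$ be the distance to $p$, and put
\[
W(p,r)=c_d\,r^{-d}\int_T(1-t_p^2/r^2)_+^2-2+\sqrt r,
\]
where $c_d$ makes the first term equal to $1$ on a flat plane. By the monotonicity formula, for small $r$ we have $W>0$ and
\begin{equation}\label{mono}
r\,\partial_rW\gtrsim\sqrt r+r^{-d-2}\int_{T\cap B_{r/2}(p)}|(t_p\nabla t_p)^\perp|^2 .
\end{equation}
If $W(p,r)=O(r^\alpha)$ for some $\alpha>0$, then the usual summation of \eqref{mono} over dyadic scales shows that $T_{p,r}$ converges at a power rate (see \cite{W1}). So it suffices to show, for each $s>k-1$, that the points without such a bound form an $\cH^s$-null set.

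Fix a small $\lambda>0$. No tangent cone at our points is flat. So we may restrict to a set $X$ on which, at all scales below some $r_0$, the current $T_{p,r}$ stays a fixed distance from the planes of multiplicity two. Decomposing further and decreasing $r_0$, we may also assume that $W$ is as small as we like at these scales. Let $p_0,\dots,p_k\in X$ lie in a ball of radius $r\ll r_0$, each at distance at least $\lambda r$ from the affine span of the previous ones. We claim that
\begin{equation}\label{split}
\sum_iW(p_i,r)\le C_1\de^2,\qquad\text{where }\de^2:=\sum_i\big(W(p_i,50r)-W(p_i,r)\big).
\end{equation}

Rescale by $r$ in normal coordinates at $p_0$. Let $V$ be the span of the points, and let $x$ be the component normal to $V$. By compactness and cone splitting, $T$ is close to a nodal cone with spine $V$, taken from a compact family. By \eqref{mono}, $\int_{T\cap B_8}(|x^\perp|^2+K)\lesssim\de^2$, and the metric is flat up to $O(\de^2)$.

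The weight $f=(1-|\cdot-p_i|^2)_+^2$ is a Lipschitz function of $y$ and $t^2$, where $t=|x|$. Choose $\tilde f(y,t)=\tilde f_1(y)\tilde f_2(t)$, with $\tilde f_2$ smooth and supported in $[2,3]$, such that $\int_0^\infty(f-\tilde f)\,t\,dt=0$ for every $y$. Then
\[
f-\tilde f=2\psi+t\,\partial_t\psi
\]
for a compactly supported Lipschitz function $\psi$ of $(y,t^2)$. Since
\[
\dv_\xi(\psi x)=2\psi+t\,\partial_t\psi+O(|x^\perp|^2+K),
\]
we get $\int_Tf=\int_T\tilde f+O(\de^2)$.

Near the support of $\tilde f$, the current consists of two smooth graphs $u(y,z)$. The functions $\nabla_yu$ and $u-z\cdot\nabla_zu$ are $O(\de)$ in $L^2$ and solve the linearized equation up to $O(\de^2)$. So they are $O(\de)$ in $C^2$. On a circle $|z|=\text{const}$, the minimal surface system then reduces to the equation of a great circle, with error $O(\de)$. Each graph is therefore $O(\de)$-close in $C^1$ to a plane containing $V$. Such a plane is a critical point of $\int\tilde f$, and on it $\int\tilde f=\int f=1/c_d$. This proves \eqref{split}.

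Call an index $i$ \emph{slow} at $p$ if
\[
W(p,50\lambda^i)<(1+C_1^{-1})\,W(p,\lambda^i).
\]
By \eqref{split}, the points of $X$ in a ball of radius $\lambda^i$ at which $i$ is slow lie within $\lambda^{i+1}$ of a $(k-1)$-plane. So they are covered by $C\lambda^{1-k}$ balls of radius $\lambda^{i+1}$, with $C=C(n)$. The whole ball is covered by $C\lambda^{-n}$ such balls.

Let $\vartheta=(s-k+1)/(2n)$. Consider the points at which at most $\vartheta I$ of the first $I$ indices are not slow. There are at most $2^I$ patterns of slow indices. Hence these points are covered by $C'(2C)^I\lambda^{(1-k-n\vartheta)I}$ balls of radius $\lambda^I$. For small $\lambda$, the $s$-dimensional contents of these coverings are summable in $I$. So at $\cH^s$-almost every point, for all large $I$, more than $\vartheta I$ indices are not slow. At such a point $W$ decays at a power rate.
\end{proof}

\subsection{The limit of the excess}
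Suppose that $(T_j,g_j)\to(\bC,e)$ with $(e,\bC)\in\cU$, and that $E(T_j,g_j)\le\de_j\to0$. Let $T_j$ be minimizing for $g_j'$, where $\|g_j'-g_j\|_{C^3}=o(\de_j)$. Apply Theorem \ref{blow} to nearly optimal pairs $S_j$. Define the \emph{limit defect} by
\[
(b,a)=\lim\de_j^{-1}\dfc(S_j,g_j)+\dfc'(v,0).
\]
We parametrize $V$ by $y$. On a fixed ball $B_{10r_1}$, the functions $q,b,a$ are bounded in $C^{N-1}$ by a constant that depends only on $\cU$ and $N$. For $p\in V\cap B_{r_1}$ put
\[
\Phi_p(r)=\sum_{i=0}^{N-2}\big(r^{i-2}|\nabla^iq(p)|+r^{i-1}|\nabla^ib(p)|+r^i|\nabla^ia(p)|\big).
\]

\begin{lem}\label{lim}
If $p_j\to p$ and $r\le r_1$, then
\[
C^{-1}\Phi_p(r)\le\liminf_j\frac{E_j(p_j,r)}{\de_j}\le\limsup_j\frac{E_j(p_j,r)}{\de_j}\le C\big(\Phi_p(r)+r^{N-3}\big).
\]
\end{lem}

\begin{proof}
For the upper bound, use minimal pairs $S_j'=S_j+\de_j(v+o(1))$. Their squared distance from $T_j$, divided by $\de_j^2$, tends to $\mu$. Their defects, divided by $\de_j$, are bounded in $C^N$ and tend to $(b,a)$. Now rescale and apply Taylor's theorem.

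For the lower bound, let $S_j'$ be pairs at scale $r$ for which the quantity in the definition of the excess is at most $B\de_j$. Lemma \ref{graph} applies with either $S_j$ or $S_j'$ as the comparison pair. So the difference $f_j$ of corresponding sheets is $O(\de_j)$ in $L^2$ outside a set of measure $O(\de_j^{2/3})$. It solves a linear elliptic system, so on nested balls $U'\Subset U$,
\[
\|f_j\|_{L^\infty(U')}\lesssim\de_j+\de_j^{1/3}\|f_j\|_{L^\infty(U)} .
\]
Three applications give $f_j=O(\de_j)$. Hence $f_j/\de_j$ converges smoothly in a ball $B_{r/C}(p)$ to a harmonic function $v'$. The measure $\mu$ is the same for $S_j'$ as for $S_j$. Therefore
\begin{gather*}
r^{-d-2}\Big(\int_{\bC\cap B_{r/C}(p)}|v-v'|^2+\mu(B_{r/C}(p))\Big)\lesssim B^2,\\
(b,a)=\lim\de_j^{-1}\dfc(S_j',g_j)+\dfc'(v-v',0).
\end{gather*}
Interior estimates for the harmonic functions $q$ and $v-v'$ give $\Phi_p(r)\lesssim B$.
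\end{proof}

\begin{lem}[Three circles]\label{three}
Let $\kappa\in(0,N-3)$ be a non-integer. For every small enough $\lambda$ there is $\e>0$ with the following property. Let $(T,g)$ be $\e$-close, and let $T$ be minimizing for a metric $g'$ with $\|g'-g\|_{C^3}\le\e E(0,\lambda)$. Then
\[
E(0,\lambda)>\lambda^\kappa E(0,1)\quad\Longrightarrow\quad E(0,\lambda^2)>\lambda^\kappa E(0,\lambda).
\]
\end{lem}

\begin{proof}
Take counterexamples with $\e\to0$, and put $\de_j=\lambda^{-\kappa}E_j(0,\lambda)$. By Lemma \ref{lim},
\[
\lambda^\kappa\le C\big(\Phi_0(\lambda)+\lambda^{N-3}\big),\qquad\Phi_0(\lambda^2)\le C\lambda^{2\kappa}.
\]
The function $\Phi_0$ is a sum of integer powers with bounded nonnegative coefficients. For small $\lambda$, the powers below $\kappa$ must contribute at least $\lambda^\kappa/(2C)$ to $\Phi_0(\lambda)$. They then contribute at least $\lambda^{\kappa+\lfloor\kappa\rfloor}/(2C)$ to $\Phi_0(\lambda^2)$. For small $\lambda$ this contradicts the second inequality.
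\end{proof}

\begin{lem}\label{zero}
In Lemma \ref{lim}, let $g_j'=g_j$. Suppose that the rescalings at $p_j$ are $\e_j$-close at all scales $r\le r_1$, where $\e_j\to0$. Let $\kappa\in(0,N-3)$ be a non-integer, and suppose that for each $j$ we have $E_j(p_j,r)=o(r^\kappa)$ as $r\to0$. Then $\Phi_p$ contains no powers below $\kappa$.
\end{lem}

\begin{proof}
Let $j$ be large. If $E_j(p_j,\lambda r)>\lambda^\kappa E_j(p_j,r)$ for some $r\le r_1$, then by Lemma \ref{three} the same holds at all scales $\lambda^ir$. This contradicts the assumed decay. So $E_j(p_j,\lambda^ir_1)\lesssim\lambda^{i\kappa}\de_j$ for all $i$, and hence $\Phi_p(\lambda^ir_1)\lesssim\lambda^{i\kappa}$.
\end{proof}

\subsection{Finishing the proof}
Fix $\cU$, $A$ and $N$. Put $\kappa=N-\frac72$, and take $\lambda$ as in Lemma \ref{three}. At each $p\in Z_A(T)$, either $E(p,r)=O(r^\kappa)$, or
\begin{equation}\label{doub}
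E(p,\lambda^{i+1})>\lambda^\kappa E(p,\lambda^i)\quad\text{for all large }i.
\end{equation}
Let $X$ be the set where \eqref{doub} holds. Since $E_N$ increases with $N$, Theorem \ref{str} follows from Lemma \ref{fast} once we show that $\dim_\cH X\le k-1$.

Suppose that $\cH^s(X)>0$ for some $s>k-1$. Then there are $p\in X$ and powers $r_j\to0$ of $\lambda$ with $\cH^s_\infty(X\cap B_{r_j}(p))\gtrsim r_j^s$. The closures of the rescaled sets subconverge to a compact set $X_\infty$ with $\cH^s_\infty(X_\infty)>0$. By upper semicontinuity of density, $X_\infty$ lies in the spine of $\bC_p$.

Fix a large $i$. Blow up at $p$ at the scales $\lambda^{-i}r_j$, with $\de_j=E(p,\lambda^{-i}r_j)$. We obtain functions $(q,b,a)$ that depend on $i$. By \eqref{doub} and Lemma \ref{lim},
\[
\Phi_0(\lambda^i)\gtrsim\lambda^{i\kappa}.
\]
By \eqref{first} and Lemma \ref{zero}, applied with exponent $1/(2A)$, all three functions vanish on $\lambda^iX_\infty$.

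By Taylor's theorem, the function
\[
\Phi_0(\lambda^i)^{-1}\,\big(\lambda^{-2i}q,\ \lambda^{-i}b,\ a\big)(\lambda^i\,\cdot)
\]
is a polynomial of degree at most $N-2$ and of norm comparable to $1$, up to an error $O(\lambda^{i/2})$. Letting $i\to\infty$, we find a nonzero polynomial on $\R^k$ that vanishes on $X_\infty$. This contradicts $\cH^s_\infty(X_\infty)>0$.\qed

\section{Proof of Theorem \ref{gen}}

Fix a chart, a compact set $\mathcal K$ in it, a neighborhood $\cU$, and $A\in\mathbb N$. Let $\mathcal B$ be the set of smooth metrics for which there are a minimizer $T$ and a point $p\in\mathcal K\cap Z_A(T)$ with
\begin{equation}\label{flat}
E_N(p,r)=O(r^m)\quad\text{for all $N$ and }m.
\end{equation}
Only countably many such sets are needed. By Theorem \ref{str}, it suffices to prove that $\mathcal B$ is nowhere dense.

\subsection{The perturbation}\label{pert}
In the coordinates of $\bC^0$, consider the symmetric tensor
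\[
\gamma=\cos(y_1+\theta)\,\re(dz\,dw).
\]
Let $(e,\bC)\in\cU$. On each plane of $\bC$, the linearized minimal surface equation for this change of metric has the form $\Delta v=\sin(y_1+\theta)\cdot\text{const}$. So it has a solution $v^{\rm per}$ that is a constant multiple of $\sin(y_1+\theta)$. The second component of $\dfc'(v^{\rm per},\gamma)$ is
\[
a^{\rm per}=\zeta\cos(y_1+\theta),
\]
where $\zeta\in\C$ depends continuously on $(e,\bC)$. At $(e^0,\bC^0)$ the planes stay minimal, so $v^{\rm per}=0$, while $m_{11}-m_{22}$ changes at a nonzero rate. Thus $\zeta\neq0$ there. The remaining condition on $\cU$ is that $\zeta\ne0$ on all of $\cU$.

Suppose that $\mathcal B$ is dense in a neighborhood of a metric $g$. This neighborhood contains all smooth metrics in a $C^{m-1}$ ball about $g$, for some $m\ge4$. Put $\e_j=j^{-m}$, and let $\chi$ be a cutoff equal to $1$ near $\mathcal K$. For large $j$ there is $g_j\in\mathcal B$ with
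\[
\big\|g_j-g-\e_j\,\chi\cos(jy_1)\re(dz\,dw)\big\|_{C^j}\le e^{-j}.
\]
Let $T_j$ and $p_j$ satisfy \eqref{flat} for $g_j$. Along a subsequence, the points $p_j$, their tangent cones and the phases $jy_1(p_j)$ modulo $2\pi$ converge. Call the limit phase $\theta$.

Put $\kappa=m+\frac12$ and $N=m+10$. Let $E_j(r)$ be the excess of $T_j$ at $p_j$ computed with the \emph{unperturbed} metric $g$. Since $p_j\in Z_A(T_j)$, there is $r_0>0$ such that the closeness hypothesis of Lemma \ref{three} holds for $g$ at all scales $r\le r_0$, for all large $j$.

\subsection{Choosing the normalization}
Let $\rho_i=\lambda^{-i}/j$ for $0\le i\le I$, where $\rho_I\in(\lambda r_0,r_0]$. Put
\[
\de_j=\e_j+\max_{0\le i\le I}\lambda^{i\kappa}E_j(\rho_i).
\]
We claim that
\begin{equation}\label{norm}
\de_j\lesssim\e_j+E_j(1/j).
\end{equation}
Suppose that the maximum exceeds a large multiple of $\e_j$, and let $i$ be the largest index that attains it. Then $i<I$, because $\lambda^{I\kappa}\lesssim j^{-\kappa}=o(\e_j)$. So $E_j(\rho_i)>\lambda^\kappa E_j(\rho_{i+1})$. At scale $\rho_{i+1}$, the metrics $g_j$ and $g$ differ in $C^3$ by $O(\e_j\lambda^{-3i})$. Since $\kappa>3$, this is a small multiple of $E_j(\rho_i)$. Lemma \ref{three} now gives $E_j(\lambda\rho_i)>\lambda^\kappa E_j(\rho_i)$. This contradicts maximality unless $i=0$, which proves \eqref{norm}.

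In particular $\de_j\to0$. Pass to a subsequence with $\e_j/\de_j\to t\in[0,1]$.

\subsection{Finishing the proof}
Fix a large $R=\lambda^{-i}$. By the definition of $\de_j$,
\[
E_j(R/j)\le R^\kappa\de_j .
\]
Let $S_j$ be nearly optimal $g$-minimal pairs at this scale. Measure lengths in units of $1/j$, with origin at $p_j$. On bounded sets $g_j=g+\e_j(\gamma+o(1))$ smoothly. So in a ball of radius comparable to $R$ there are $g_j$-minimal pairs
\[
S_j'=S_j+\e_j(v^{\rm per}+o(1)).
\]

Apply Theorem \ref{blow} to $T_j$, $g_j$, $S_j'$ and $\de_j$. The second component of the limit defect is
\[
a=a^0+t\zeta\cos(y_1+\theta),
\]
where $a^0$ is the second component of $\lim\de_j^{-1}\dfc(S_j,g)+\dfc'(v,0)$. The scale-invariant norms of $\de_j^{-1}\dfc(S_j,g)$ and of the harmonic function $v$ at radius $R$ are $O(R^\kappa)$. Hence
\[
|\nabla^\ell a^0(0)|\le CR^{\kappa-\ell}\qquad(\ell\le N-2),
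\]
with $C$ independent of $R$.

By \eqref{flat} and Lemma \ref{zero}, the function $\Phi_0$ contains no powers below $N-3$. In particular $\nabla^\ell a(0)=0$ for $\ell=m+1$ and $\ell=m+2$. One of these two derivatives of $\cos(y_1+\theta)$ has modulus at least $1/2$ at the origin. So $t|\zeta|\le CR^{-1/2}$. Since $R$ is arbitrary, $t=0$.

Thus $\e_j=o(\de_j)$. For each fixed $R$, Lemma \ref{lim} now applies at scale $R/j$ with the metric $g$, the pairs $S_j$ and the normalization $R^\kappa\de_j$. The pairs $S_j$ and $S_j'$ differ by $o(\de_j)$. So up to scaling, the limit defect and the measure $\mu$ are the ones just considered, and $\Phi_0$ again contains no powers below $N-3$. Lemma \ref{lim} with $r=1/R$ gives
\[
\limsup_j\frac{E_j(1/j)}{\de_j}\le CR^{\kappa-(N-3)} .
\]
Letting $R\to\infty$, we get $\e_j+E_j(1/j)=o(\de_j)$. This contradicts \eqref{norm}. So $\mathcal B$ is nowhere dense, and Theorem \ref{gen} is proved.\qed

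\end{document}
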